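\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gen}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\one}{\mathbf{1}_-}
\newcommand{\hP}{\widehat\Psi}
\newcommand{\Am}{A^{\mathrm{mm}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title[The $c=1$ string and matrix quantum mechanics]{Ward Identities and the Duality between the $c=1$ String and Matrix Quantum Mechanics in Every Genus}
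\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering amplitudes of the $c=1$ string equal those of matrix quantum mechanics, in every genus and for any number of tachyons. The string amplitudes are defined as integrals over the moduli space of correlation functions of probabilistic Liouville Conformal Field Theory with central charge $25$, at Euclidean momenta for which we show that the integrals converge.

The proof has two parts. A conformal Ward identity, integrated by parts over the moduli space, gives a difference equation that relates different genera. A study of long cylinders shows that the singularities of an amplitude are determined by simpler amplitudes. Together these properties leave only one solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

\noindent Liouville Conformal Field Theory (LCFT) entered physics as one factor in the integrand of string theory. Its correlation functions were meant to be multiplied by those of a matter theory and integrated over the moduli space $\M_{\gen,n}$ of Riemann surfaces of genus $\gen$ with $n$ marked points. The integrand is now well understood. It was constructed in \cite{DKRV,DRV,GRV}, its conformal Ward identities were derived in \cite{KRV1,Oik}, and for central charge larger than $25$ it was computed by the conformal bootstrap in \cite{KRV2,GKRV,BGKRX}. Much less is known about the integrals.

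In higher genus the Ward identities of \cite{Oik} contain a term that conformal symmetry does not determine, namely a derivative along the moduli space. Under the integral sign this term can be integrated by parts. We use this to evaluate the integrals for the $c=1$ string, where the matter is one free boson. It has been conjectured since the early 1990s that this string theory is equivalent to the quantum mechanics of a large Hermitian matrix. We first describe the two sides of the conjecture.

\subsection{The $c=1$ string}

Let $\bk=(k_1,\dots,k_n)\in\R^n$ be momenta with sum zero. On a closed surface $(\Sigma,g)$ let $X$ be the Gaussian Free Field (GFF) with covariance $\sim-\log d_g(x,y)$, and let $Z_0=(\det'\Delta_g/v_g(\Sigma))^{-1/2}$ be its partition function. Put
\begin{align*}
F_L=Z_0^{-25}\Big\langle\prod_jV_{2-|k_j|}(x_j)\Big\rangle_g\,,\qquad F_M=\E\Big[\prod_je^{ik_jX(x_j)}\Big]\,.
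\end{align*}
The bracket is the LCFT correlation function at $\gamma=2$ (Section \ref{sec:lcft}), and the exponentials are renormalized in the usual way. The conformal anomaly cancels in $F_L$, and the conformal weights of $F_L$ and $F_M$ at $x_j$ are $1-k_j^2/4$ and $k_j^2/4$. Let $\nu$ be Polyakov's measure for $26$ free bosons (Section \ref{sec:geometry}). Then $F_LF_M\nu$ is the product of the Liouville, matter and ghost contributions, and it is a measure on $\M_{\gen,n}$. The \emph{string amplitude} is
\begin{align}\label{amplitude}
A_{\gen,n}(\bk)=\int_{\M_{\gen,n}}\omega_{\gen,n}(\bk)\,,\qquad \omega_{\gen,n}(\bk)=\frac{C_\gen C_*^n}{\prod_j\ell(|k_j|)}F_LF_M\,\nu\,,\qquad \ell(\kappa)=\frac{\Gamma(1-\kappa)}{\Gamma(\kappa)}\,.
\end{align}
Here $\ell$ is the customary leg factor, and the integrand is extended to $k_j=0$ by continuity. The positive constants $C_\gen$ and $C_*$ are not free. Factorization at the boundary of the moduli space determines $C_\gen C_*^n$ up to a factor $g_s^{2\gen-2+n}$, and we fix the string coupling $g_s$ by $A_{0,3}=1$ (Lemma \ref{sewing}).

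\subsection{Matrix quantum mechanics}

The singlet sector of the matrix model consists of free fermions in an inverted harmonic potential. To all orders in $\hbar=i/\mu$, where $\mu$ is the Fermi energy, their reflection coefficient at Euclidean energy $p$ is
\begin{align*}
r(p)=\hbar^p\,\frac{\Gamma(\hf+\hbar^{-1}+p)}{\Gamma(\hf+\hbar^{-1})}=\exp\sum_{m\geq1}\frac{(-1)^{m+1}\hbar^m}{m(m+1)}\big(B_{m+1}(p+\hf)-B_{m+1}(\hf)\big)\,.
\end{align*}
The $B_m$ are Bernoulli polynomials, and $r$ is viewed as a formal series. For a positive integer $R$ take fermion modes $\psi_p,\psi_p^*$ with $p\in(\Z+\hf)/R$, and the vacuum in which the levels $p<0$ are filled. Set
\begin{align*}
J_k=\sum_p\psi^*_{p+k}\psi_p\quad(0\neq k\in\Z/R)\,,\qquad S=\exp\sum_p\log r(p):\!\psi_p^*\psi_p\!:\,.
\end{align*}
The matrix model amplitudes $\Am_{\gen,n}$ of Moore, Plesser and Ramgoolam \cite{MPR,DMP} are defined by the connected vacuum expectations
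\begin{align}\label{mm}
\lim_{R\to\infty}\frac1R\Big\langle\prod_{k_j<0}J_{k_j}\;S\prod_{k_j>0}J_{k_j}\Big\rangle^{\rm conn}=\prod_j|k_j|\sum_{\gen\geq0}(-1)^{3\gen-3+n}\hbar^{2\gen-2+n}\Am_{\gen,n}(\bk)\,.
\end{align}
For $2\gen-2+n>0$ they are continuous and piecewise polynomial. For example $\Am_{0,3}=1$ and
\begin{align*}
\Am_{0,4}=1-\hf\big(|k_1+k_2|+|k_1+k_3|+|k_1+k_4|\big)\,,\qquad\Am_{1,2}(k,-k)=\tfrac1{24}(1-|k|)(1+|k|-k^2)\,.
\end{align*}

\subsection{Earlier work}

On the sphere the amplitudes were obtained in \cite{DK} by a formal continuation from resonant momenta. The integrals \eqref{amplitude} were evaluated numerically in \cite{BRY}, and recently in \cite{CWYZ} for $n\leq6$ in genus zero and $n\leq3$ in genus one. An intersection number formula was obtained in \cite{CER} from the conjectural solution of another string theory. On the rigorous side, the convergence of the integral for $n=0$ and $\gen\geq2$ is the main result of \cite{GRV}.

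The idea of constraining the amplitudes by the currents of the \emph{discrete states} comes from physics \cite{Kle,WZ,Ver}. Identities of this kind in higher genus were derived formally, and compared with the matrix model, by Hamada \cite{Ham}. Proposition \ref{ward} is a rigorous version of one of them. By itself it cannot determine the amplitudes, because a solution of its homogeneous part can be multiplied by any periodic function of the momenta.

\subsection{Main result}

Let $U_{\gen,n}$ be the set of $\bk\in\R^n$ with $\sum_jk_j=0$ and $|k_i|+|k_j|<2$ for all $i\neq j$. For $(\gen,n)=(0,3)$ we also require $|k_j|<1$. These conditions say that the Seiberg bounds hold on the surface and on every component of every degeneration of it.

\begin{theorem}\label{main}
Let $\gen\geq0$ and $n\geq2$ with $2\gen-2+n>0$. For every $\bk\in U_{\gen,n}$ the integral \eqref{amplitude} converges absolutely, and
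\begin{align*}
A_{\gen,n}(\bk)=\Am_{\gen,n}(\bk)\,.
\end{align*}
\end{theorem}

The S-matrix of the string at real energies is defined by analytic continuation from these momenta \cite{BRY,CWYZ}. Hence it exists and agrees with that of the matrix model to all orders in the genus expansion. We make no claim about non-perturbative effects.

The proof is an induction. We show that the first difference $A-\Am$ that could be non-zero is analytic in $\bk$, although neither term is. The Ward identity shifts one momentum by $+1$, and its mirror image shifts one by $-1$. Their compatibility for the amplitude with one more point forces the difference to be constant, and the constant must vanish.

Sections \ref{sec:geometry} and \ref{sec:lcft} contain the geometric and probabilistic preliminaries. Section \ref{sec:cyl} treats LCFT on long cylinders at $\gamma=2$, a value not covered by the bootstrap of \cite{GKRV}. Section \ref{sec:reg} proves convergence and describes the singularities of the amplitudes, and Section \ref{sec:ward} derives the Ward identity. Section \ref{sec:mm} checks the same properties for the matrix model, and Section \ref{sec:proof} proves Theorem \ref{main}.

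\section{Geometric background}\label{sec:geometry}

Integrals over moduli spaces are orbifold integrals. The canonical class of the Deligne--Mumford compactification $\Mb_{\gen,n}$ is $13\lambda+\sum_j\psi_j-2\delta$, see \cite{ACG}. The corresponding trivialization is the Mumford form. The measure $\nu$ is its squared modulus times $(\det\operatorname{Im}\Pi)^{-13}$, where $\Pi$ is the period matrix. By \cite{BK} this is $Z_0^{26}$ times the ghost measure. Adding a marked point $x$ multiplies $\nu$ by $d^2x$.

\subsection{Plumbing coordinates}

Fix a stable curve with dual graph $\Gamma$. Nearby curves are obtained from bordered surfaces $\Sigma_v$, one for each vertex, depending on parameters $m$. For each edge $e$ we glue in a flat cylinder of circumference $2\pi$, length $t_e>t_0$ and twist $\theta_e$. For each marked point we glue in a fixed cap. Then $m$ and $q_e=e^{-t_e+i\theta_e}$ are coordinates on $\Mb_{\gen,n}$. We always use metrics of this form, and we may take $t_0$ as large as we like.

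We assign momenta $k_e$ to the oriented edges so that momentum is conserved at each vertex. They are linear functions of $\bk$ and of the \emph{loop momenta} $\mathbf p$, which are the momenta of the edges outside a spanning tree.

\begin{lemma}\label{matter}
In plumbing coordinates
\begin{align*}
Z_0^{-25}F_M\,\nu=\int d\mathbf p\;\cB\;\prod_ee^{-t_e(k_e^2/2+1/12)}dt_e\,d\theta_e\;dm\,,
\end{align*}
where $\log\cB$ is a quadratic polynomial in the momenta, with coefficients smooth in $(m,q)$ up to $q=0$. At $q_e=0$, $\cB$ is a positive constant times the same function for the curve normalized at $e$, with momenta $\pm k_e$ at the two new marked points. The constant depends only on the genera involved. Inserting derivatives of $X$ at a marked point multiplies $\cB$ by a polynomial in the momenta with smooth coefficients.
\end{lemma}

\begin{proof}
This combines three classical facts. First, the Mumford form is a non-vanishing holomorphic multiple of $dm\prod dq_e/q_e^2$. Its leading coefficient on a boundary divisor is a constant times the Mumford form of the normalization, since the two trivialize the same line bundle on a compact space.

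Second, in terms of the prime form $E$ and the Abel map $\mathfrak a$,
\begin{align*}
(\det\operatorname{Im}\Pi)^{-1/2}F_M=\prod_{i<j}|E(x_i,x_j)|^{k_ik_j}\int_{\R^\gen}e^{-\pi p\cdot\operatorname{Im}\Pi\,p-2\pi p\cdot\operatorname{Im}\sum_jk_j\mathfrak a(x_j)}dp\,.
\end{align*}
Choose the $A$-cycles so that their span contains the vanishing cycles. By the degeneration formulas of \cite[Ch.~III]{Fay}, the total exponent is $-\hf\sum t_ek_e^2$ plus a quadratic form with smooth coefficients, which at $q_e=0$ is that of the normalization. We integrate out the momenta of the handles inside the $\Sigma_v$. Derivatives of $X$ are obtained by differentiating this formula with extra marked points.

Third, $Z_0(\det\operatorname{Im}\Pi)^{1/2}$ is $\prod e^{t_e/12}$ times a smooth positive function, which factorizes at $q_e=0$ up to a constant. Indeed, sewing the free field writes $Z_0$ as a Gaussian integral over $\mathbf p$ with the quadratic form just described. The integrand at $\mathbf p=0$ is $\prod e^{t_e/12}$ times a convergent power series in $q,\bar q$, and its leading coefficient is given by the vacuum state on the cylinders.

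The product of the three factors contains $e^{2t_e}e^{-t_ek_e^2/2}e^{-25t_e/12}$, as claimed.
\end{proof}

\subsection{Schiffer variation}

Let $z$ be a further point of the surface and $w$ a coordinate centered at $z$. The Schiffer variation cuts out a small disc around $z$ and glues it back along the flow of $w^{-1}\partial_w$. We write $\cL$ for the resulting holomorphic derivative of a function with conformal weights $\Delta_j$ at the $x_j$. The sign is such that on the sphere
\begin{align}\label{schiffer}
\cL=\sum_j\Big(\frac{\partial_{x_j}}{z-x_j}+\frac{\Delta_j}{(z-x_j)^2}\Big)\,.
\end{align}
In general $\cL$ is a first order operator with holomorphic coefficients and the same poles. It includes the derivative along the moduli that is denoted by $T_m$ in \cite{Oik}. If $h$ is a function on $\M_{\gen,n}$, then $\cL h$ is $\partial h$, viewed as a quadratic differential and evaluated at $z$.

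Let $\st(z)=-\E[:\!(\partial X(z))^2\!:]$, where the Wick ordering subtracts the singularity $-\log|z-z'|$ of the covariance. Define
\begin{align*}
\cD_L=\partial_z^2+\cL+25\,\st\,,\qquad\cD_M=\partial_z^2-\cL-\st\,.
\end{align*}
The first operator acts on functions with holomorphic weight $-\frac54$ at $z$ and $1-\Delta_j$ at $x_j$. The second acts on functions with holomorphic weight $\frac14$ at $z$ and $\Delta_j$ at $x_j$. They represent the level two singular vectors of central charges $25$ and $1$. In particular they do not depend on the coordinate, and they raise the weight at $z$ by two. The next lemma is a case of the duality $c\leftrightarrow26-c$ of \cite{BS}.

\begin{lemma}\label{adjoint}
The transpose of $\cD_L$ with respect to $\nu\,d^2z$ is $\cD_M$.
\end{lemma}

\begin{proof}
The difference of the two operators has order zero, so it is multiplication by a quadratic differential $\Phi(z)$. The only terms of $\Phi$ that are not obviously holomorphic are $13\,\cL\log\det\operatorname{Im}\Pi+26\,\st$. By Rauch's variational formula their sum is a multiple of the Bergman projective connection. Thus $\Phi$ is holomorphic in $z$ and in the moduli.

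A marked point contributes a term $v(x_j)\partial_{x_j}+\Delta v'(x_j)$ to $\cL$. Its transpose is minus the same term with $\Delta$ replaced by $1-\Delta$. Hence $\Phi$ does not depend on the $x_j$.

At a smooth point of a nodal curve the Schiffer variation is a holomorphic vector field tangent to the boundary of the moduli space. Its divergence with respect to $dm\prod dq_e/q_e^2$ is therefore regular, and so is the Bergman projective connection. The nodes have codimension two in the universal curve, so $\Phi$ extends over all of it. In genus $0$ this gives $\Phi=0$. In genus $1$, $\Phi$ is a modular form of weight two, hence zero. For $\gen\geq2$ it is a logarithmic one-form on $\Mb_\gen$. Such forms inject into $H^1(\M_\gen,\C)$ by \cite{Del}, and this group vanishes because the mapping class group has finite abelianization.
\end{proof}

\section{Liouville Conformal Field Theory}\label{sec:lcft}

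\subsection{Correlation functions}

For $\gamma<2$ let $Q=\frac2\gamma+\frac\gamma2$ and $\phi=c+X$ with $c\in\R$. Let
\begin{align*}
M_\gamma=\mu_\gamma\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps}dv_g\,,\qquad\mu_\gamma=\pi^{-1}\ell(\gamma^2/4)\,,
\end{align*}
where $\phi_\eps$ is the circle average. As $\gamma\to2$ we have $\mu_\gamma\sim1/\pi(2-\gamma)$, and $M_\gamma$ converges in probability to a multiple $M=M_2$ of the critical chaos \cite{APS}. This measure charges every open set and no fixed circle. For $c=0$ and a ball $B$ we show in Appendix \ref{app:moments} that
\begin{align}\label{moments}
\sup_{3/2\leq\gamma\leq2}\E\big[M_\gamma(B)^s\big]<\infty\qquad\text{for all }s\in(-\infty,1)\,.
\end{align}
Under the Seiberg bounds $\alpha_j<Q$ and $\sum\alpha_j>Q\chi(\Sigma)$, the correlation functions are
\begin{align*}
\Big\langle\prod_jV_{\alpha_j}(x_j)\Big\rangle_g=Z_0\lim_{\eps\to0}\int_\R\E\Big[\prod_j\eps^{\alpha_j^2/2}e^{\alpha_j\phi_\eps(x_j)}\,e^{-\frac Q{4\pi}\int K_g\phi\,dv_g-M_\gamma(\Sigma)}\Big]dc\,.
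\end{align*}
By the Girsanov theorem they are negative moments of a chaos, so by \eqref{moments} they converge as $\gamma\to2$. From now on $\gamma=Q=2$ unless stated otherwise. The limit of the DOZZ formula \cite{KRV2} for the weights $2-\kappa_j$ is a constant times
\begin{align}\label{dozz}
\frac{\prod_{j=1}^3\ell(\kappa_j)\,u(\kappa_j)}{\prod_{\pm,\pm}u\big(\hf(\kappa_1\pm\kappa_2\pm\kappa_3)\big)}\,,
\end{align}
where $u(x)=\Upsilon_1(1+x)$ is even and entire, with no zero in $(-1,1)$. After division by $\prod\ell(\kappa_j)$, the expression \eqref{dozz} is even in each $\kappa_j$, and it is constant on the plane $\kappa_3=\kappa_1+\kappa_2$.

\subsection{Segal's amplitudes}

A field on the circle is a pair $(c,\varphi)$ consisting of its mean and its non-constant part. We give $c$ the Lebesgue measure and $\varphi$ the law of the GFF on the circle, and we set
\begin{align*}
H_a=e^{-a|c|}L^2\,,\qquad a\in\R\,.
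\end{align*}
The bilinear pairing of $H_a$ with $H_{-a}$ is written $(\cdot,\cdot)$, and $\one$ is the indicator function of $\{c<0\}$.

On a cylinder the mean evolves as a Brownian motion $B_t$. The field $\varphi_t$ is an independent Ornstein--Uhlenbeck process with generator $-\sN$. The kernel of $\sN$ consists of the constants, and its next eigenvalue is $1$. Put
\begin{align*}
T_tf(c,\varphi)=\E_{c,\varphi}\big[f(B_t,\varphi_t)\,e^{-M([0,t]\times S^1)}\big]\,,\qquad\Psi_\kappa=\lim_{t\to\infty}e^{-t\kappa^2/2}\,T_te^{-\kappa c}\quad(\kappa>0)\,.
\end{align*}
The limit is decreasing, and $T_t\Psi_\kappa=e^{t\kappa^2/2}\Psi_\kappa$. For $q=e^{-t+i\theta}$ we write $T_q$ for $T_t$ followed by the rotation by $\theta$. The kernel of $T_t$ is symmetric and is dominated by that of the free semigroup $T_t^0$. Hence $T_t$ is a contraction of $L^2$, it is Hilbert--Schmidt from $H_a$ to $H_{a'}$ for $a'<a$, and
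\begin{align}\label{Tbound}
\|T_t\|_{H_a\to H_a}\leq2e^{ta^2/2}\,.
\end{align}
We identify operators with their kernels, so that $T_q\in H_{-b}\otimes H_{-b}$ for all $b>0$.

\begin{proposition}[\cite{GKRV}]\label{segal}
Each bordered piece $\Sigma_v$ has an amplitude $\cA_v$, which is a non-negative function of its boundary fields. It satisfies
\begin{align}\label{seiberg}
\cA_v\in\bigotimes_iH_{a_i}\qquad\text{whenever}\quad\sum_ia_i<-2\chi(\Sigma_v)\,,
\end{align}
with norm locally bounded in $m$. Up to universal constants, gluing surfaces corresponds to pairing amplitudes, a flat cylinder has amplitude $e^{t/12}T_q$, and a cap with the insertion $V_{2-\kappa}$ has amplitude $\Psi_\kappa$.
\end{proposition}

This is proved in \cite{GKRV} for $\gamma<2$, with $Q$ in place of $2$. An amplitude is a Gaussian density times the conditional expectation of $e^{-M_\gamma(\Sigma_v)}$ given the boundary fields. The bound \eqref{seiberg} uses only Gaussian estimates and, as $c\to+\infty$, negative moments of the chaos. By \eqref{moments} it is uniform in $\gamma$, and the statement for $\gamma=2$ follows by dominated convergence.

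\section{Long cylinders}\label{sec:cyl}

We only need the bottom of the spectrum of $T_t$, which we study by comparison with a hard wall at $c=0$. Fix a large time $\tau$, and write $T=T_\tau$ and $\lambda=e^{\tau\kappa^2/2}$. Let $T^D$ be the free semigroup at time $\tau$, killed on $\{c\geq0\}$, and put $K=T-T^D$. The letter $\beta$ denotes a number smaller than $1$ that can be made arbitrarily close to $1$ by increasing $\tau$.

\begin{lemma}\label{key}
For every $a\in\R$ the operator $K:H_a\to H_{a+\beta}$ is compact. For $f=f(\varphi)\in L^2$,
\begin{align}\label{plane}
T(\one e^{-ac}f)\equiv\one e^{-ac}e^{\tau(a^2/2-\sN)}f\mod H_{\beta-a}\,.
\end{align}
\end{lemma}

\begin{proof}
Write the mass of the cylinder as $e^{2c}M'$, and let $p=2/(1+e^{-\tau})$ and $p'=2/(1-e^{-\tau})$. By \eqref{moments},
\begin{align}\label{wall}
\big\|e^{-e^{2c}M'}-\one(c)\big\|_{L^{p'}}\leq Ce^{-\beta|c|}\,.
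\end{align}
By Nelson's hypercontractivity, $\|f_1(\varphi_0)f_2(\varphi_\tau)\|_{L^p}\leq\|f_1\|_2\|f_2\|_2$. H\"older's inequality now gives
\begin{align*}
\big|\big(f_1,(T-\one T^0_\tau)f_2\big)\big|\leq C\int e^{-\beta|c|}\,\|f_1(c,\cdot)\|_2\,\big(\E_c\|f_2(B_\tau,\cdot)\|_2^2\big)^{1/2}dc\,.
\end{align*}
So $T-\one T_\tau^0$ maps $H_a$ to $H_{a+\beta}$, which gives \eqref{plane} after a slight decrease of $\beta$. The kernel of $\one T_\tau^0-T^D$ has Gaussian decay in both means, so $K$ also maps $H_a$ to $H_{a+\beta}$. Finally $\mathbf 1_{|c|<L}K$ is Hilbert--Schmidt, and it converges to $K$ in norm as $L\to\infty$ if we decrease $\beta$ once more.
\end{proof}

In the same way, \eqref{wall} and H\"older's inequality show the following. If $\xi$ is a Gaussian variable and $e^{2c}M'$ is the mass of a compact piece of surface, then
\begin{align}\label{plane2}
e^{-ac}\,\E\big[e^\xi e^{-e^{2c}M'}\,\big|\,\varphi\big]\equiv\one e^{-ac}\,\E[e^\xi\,|\,\varphi]\mod H_{\beta-a}\,.
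\end{align}

The function $\Psi^D_\kappa=\one(e^{-\kappa c}-e^{\kappa c})$ satisfies $T^D\Psi_\kappa^D=\lambda\Psi_\kappa^D$, and for $\kappa>0$ it differs from $e^{-\kappa c}$ by an element of $L^2$. Hence $\Psi_\kappa=\lim_j\lambda^{-j}T^j\Psi^D_\kappa$, that is,
\begin{align}\label{series}
\Psi_\kappa=\Psi_\kappa^D+\sum_{j\geq0}\lambda^{-j-1}T^jK\Psi_\kappa^D\,.
\end{align}
By \eqref{Tbound} the series converges in $H_{-a}$ when $\max(\kappa-\beta,0)<a<\kappa$, also for nearby complex $\kappa$. Thus $\Psi_\kappa$ is analytic in $\kappa>0$.

\subsection{The propagator}

For $\kappa>0$ put
\begin{align*}
\hP_\kappa=\frac{\Psi_\kappa}{\ell(\kappa)}\,,\qquad\cR(\kappa)=\frac{\ell(\kappa)}{\ell(-\kappa)}\,,\qquad G(\kappa)=\int_{t>t_0}e^{-t\kappa^2/2}\,T_q\,\frac{dt\,d\theta}{2\pi}\,.
\end{align*}

\begin{proposition}\label{scattering}
Let $b>0$. Then $\hP_\kappa\in H_{-b}$ and $G(\kappa)\in H_{-b}\otimes H_{-b}$ extend holomorphically to a disc around $\kappa=0$, where
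\begin{align}\label{odd}
\hP_{-\kappa}=\hP_\kappa\,,\qquad G(\kappa)-G(-\kappa)=-\kappa\,\hP_\kappa\otimes\hP_\kappa\,.
\end{align}
Moreover, for $0<\kappa<\hf$ there is $\eps>0$ such that
\begin{align}\label{reflect}
\Psi_\kappa\equiv\one\big(e^{-\kappa c}+\cR(\kappa)e^{\kappa c}\big)\mod H_{\kappa+\eps}\,.
\end{align}
\end{proposition}

\begin{proof}
We may assume that $b$ is small. Let $\rho^D_\kappa=(\lambda-T^D)^{-1}$ and $\rho_\kappa=(\lambda-T)^{-1}$. On functions with mean zero in $\varphi$, the Neumann series for $\rho^D_\kappa$ converges on $H_a$ for $|a|\leq1$. On functions of $c$ alone, $\rho_\kappa^D-\lambda^{-1}$ has the kernel $h(c-c')-h(c+c')$ on $\{c,c'<0\}$, where $h$ has Fourier transform $(\lambda-e^{-\tau\xi^2/2})^{-1}-\lambda^{-1}$. Moving the contour past the pole $\xi=\pm i\kappa$ gives
\begin{align*}
h(x)=\frac{e^{-\kappa|x|}}{\tau\lambda\kappa}+h_1(x)\,.
\end{align*}
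Here $h_1$ decays faster than $e^{-\kappa|x|}$ by a fixed exponential rate, and it is even and holomorphic in $\kappa$ near $0$. Therefore $\rho_\kappa^D:H_b\to H_{-b}$ is holomorphic near $0$, and
\begin{align}\label{dirichlet}
\rho_\kappa^D-\rho_{-\kappa}^D=\frac{\Psi_\kappa^D\otimes\Psi_{-\kappa}^D}{\tau\lambda\kappa}\,,\qquad\rho_\kappa^Df\equiv\frac{(\Psi^D_\kappa,f)}{\tau\lambda\kappa}\,\one e^{\kappa c}\mod H_b\quad(f\in H_b)\,.
\end{align}
The second formula also holds for $0<\kappa<\hf$ with $b=\kappa+\eps$.

We claim that $1-K\rho_0^D$ is injective on $H_b$. If $f=K\rho_0^Df$, then $v=\rho_0^Df$ satisfies $Tv=v$. By \eqref{dirichlet}, $|v|\leq C+v_1$ with $0\leq v_1\in L^2$, so $|v|\leq C\,T_t1+T_t^0v_1$ for $t\in\tau\mathbb N$. The last term tends to $0$ in $L^2$. Also $T_t1\to0$, because the infinite cylinder has infinite mass. Indeed $B_t\geq0$ on infinitely many unit intervals, and the masses of the non-constant part over unit intervals are positive and identically distributed. Hence $v=0$ and $f=Kv=0$.

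By the Fredholm alternative, $\rho_\kappa=\rho_\kappa^D(1-K\rho_\kappa^D)^{-1}:H_b\to H_{-b}$ is holomorphic near $0$. By \eqref{series}, so is $\Psi_\kappa=(1+\rho_\kappa K)\Psi_\kappa^D$, and $\Psi_0=0$. The resolvent identities and \eqref{dirichlet} give
\begin{align}\label{stone}
\rho_\kappa-\rho_{-\kappa}=(1+\rho_\kappa K)(\rho_\kappa^D-\rho_{-\kappa}^D)(1+K\rho_{-\kappa})=\frac{\Psi_\kappa\otimes\Psi_{-\kappa}}{\tau\lambda\kappa}\,.
\end{align}
Since $\Psi_\kappa=\Psi^D_\kappa+\rho_\kappa^DK\Psi_\kappa$, formula \eqref{reflect} holds with the coefficient $\cR'(\kappa)=-1+(\Psi_\kappa^D,K\Psi_\kappa)/\tau\lambda\kappa$ in place of $\cR(\kappa)$. This coefficient is analytic near $[0,\beta/2)$. The kernel \eqref{stone} is symmetric, so $\Psi_\kappa$ and $\Psi_{-\kappa}$ are proportional. Comparing the coefficients of $e^{\kappa c}$ gives $\Psi_\kappa=\cR'(\kappa)\Psi_{-\kappa}$. Now pair both sides with the amplitude of a disc with two insertions $V_{3/2}$, which lies in $H_b$. By \eqref{dozz} we get $\cR'=\cR$. This proves \eqref{reflect} and the evenness of $\hP$. Finally
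\begin{align}\label{Grho}
G(\kappa)=\lambda\Big(\int_{t_0<t<t_0+\tau}e^{-t\kappa^2/2}\,T_q\frac{dt\,d\theta}{2\pi}\Big)\rho_\kappa\,.
\end{align}
The factor in front of $\rho_\kappa$ is even and entire in $\kappa$, is Hilbert--Schmidt from $H_{-b/2}$ to $H_{-b}$, and multiplies $\Psi_\kappa$ by $\tau\lambda$. As $\ell(\kappa)\ell(-\kappa)=-\kappa^2$, \eqref{stone} gives \eqref{odd}.
\end{proof}

We write $\hP_k=\hP_{|k|}$ for real $k$. It is analytic in $k\in(-2,2)$. By monotone convergence the integral defining $G(0)$ converges in $H_{-b}\otimes H_{-b}$.

\subsection{A degenerate field on the cylinder}

We write $T_{t_1}VT_{t_2}$ for the operator defined like $T_{t_1+t_2}$, but with the field $V_{-1}$ inserted at the point $(t_1,0)$ of the cylinder. The function $T_uV\Psi_\kappa$ is defined similarly.

\begin{lemma}\label{leg}
Let $0<\kappa<\hf$ and $a>1+\kappa$. As $u\to\infty$, in $H_{-a}$,
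\begin{align*}
T_uV\Psi_\kappa=e^{u(1+\kappa)^2/2}\,\Psi_{1+\kappa}+\cR(\kappa)\,e^{u(1-\kappa)^2/2}\,\Psi_{1-\kappa}+o\big(e^{u(1-\kappa)^2/2}\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
Put $a_\pm=1\pm\kappa$. Take $\beta>2\kappa$, and take $a'<a_-$ close to $a_-$. By \eqref{reflect} and \eqref{plane2},
\begin{align*}
T_1V\Psi_\kappa\equiv\sum_\pm\one e^{-a_\pm c}f_\pm(\varphi)\mod H_{-a'}\,,\qquad\E f_+=e^{a_+^2/2}\,,\quad\E f_-=\cR(\kappa)e^{a_-^2/2}\,.
\end{align*}
By \eqref{Tbound}, elements of $H_{-a'}$ contribute only to the error. By \eqref{series}, $\one e^{-a_\pm c}\equiv\Psi_{a_\pm}$ modulo $H_{-a'}$, so the means of $f_\pm$ give the two main terms.

For $f$ with mean zero let $v_j=\one e^{-a_\pm c}e^{j\tau(a_\pm^2/2-\sN)}f$. Then
\begin{align*}
T^mv_0=v_m+\sum_{j<m}T^{m-1-j}(Tv_j-v_{j+1})\,.
\end{align*}
By \eqref{plane}, $Tv_j-v_{j+1}$ has norm $O(e^{j\tau(a_+^2/2-1)})$ in $H_{-a'}$. Since $\kappa<\hf$ we have $a_+^2/2-1<a_-^2/2$. Thus $T^mv_0$ is part of the error too.
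\end{proof}

\begin{lemma}\label{neck}
Let $t_1,t_2\geq1$, $t=t_1+t_2$ and $r=t_2/t$. For $b>0$ the kernels
\begin{align*}
\mathcal N_{t_1,t_2}=\sqrt{2\pi t}\;e^{-t_1t_2/2t}\;T_{t_1}VT_{t_2}
\end{align*}
are uniformly bounded in $H_{-r-b}\otimes H_{r-1-b}$. If $t\to\infty$ and $r\to p\in(0,1)$, they converge weakly to $\Psi_p\otimes\Psi_{1-p}=\hP_p\otimes\hP_{1-p}$.
\end{lemma}

\begin{proof}
Without the potential, $\mathcal N_{t_1,t_2}$ is $e^{-(c-c')^2/2t}e^{-rc-(1-r)c'}$ times the kernel of the operator $e^{-t_1\sN}:\!e^{-\varphi(0)}\!:e^{-t_2\sN}$. The latter is bounded in $L^2$ and tends to $1\otimes1$. This gives the bound.

The potential multiplies the free kernel by the conditional expectation of $e^{-M}$. By the Girsanov theorem the mean of the field is now a Brownian bridge from $c$ to $c'$, plus a piecewise linear function. This function decreases with slope $r$ from one end and with slope $1-r$ from the other. The non-constant part is shifted by a function that is bounded above and decays exponentially away from the insertion.

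Within a fixed distance $L$ of the two ends, the fields converge to the independent fields with drifts $-p$ and $p-1$ that define $\Psi_p$ and $\Psi_{1-p}$. For small $s>0$, the $s$-th moment of the mass at distance between $j$ and $j+1$ from the nearer end decays exponentially in $j$, uniformly in $t$. So the remaining mass tends to zero in probability as $L\to\infty$, and the convergence follows. The last equality holds because $\ell(p)\ell(1-p)=1$.
\end{proof}

\section{Regularity of the amplitudes}\label{sec:reg}

\subsection{Factorization and convergence}

By Lemma \ref{matter} and Proposition \ref{segal}, after absorbing constants in $\cB$ we have
\begin{align}\label{chart}
\omega_{\gen,n}(\bk)=\int d\mathbf p\;\cB\;\Big(\bigotimes_v\cA_v\,,\ \bigotimes_j\hP_{k_j}\otimes\bigotimes_ee^{-t_ek_e^2/2}\,T_{q_e}\frac{dt_e\,d\theta_e}{2\pi}\Big)\,dm\,.
\end{align}

\begin{lemma}\label{sewing}
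There is a unique choice of $C_\gen,C_*>0$ such that $A_{0,3}=1$ and the following holds. If in \eqref{chart} we fix $k_e$, replace the factor of the edge $e$ by $\hP_{k_e}\otimes\hP_{k_e}$ and set $q_e=0$ in $\cB$, then we obtain the integrand $\omega$ of the curve normalized at $e$. For a separating edge this means the product of the two integrands.
\end{lemma}

\begin{proof}
By Lemma \ref{matter} and Proposition \ref{segal} this holds up to a positive factor depending only on the genera, and $A_{0,3}$ is constant by \eqref{dozz}. The two conditions in genus zero determine $C_0$ and $C_*$. The condition for a non-separating edge determines $C_\gen$ from $C_{\gen-1}$. For a separating edge, pinch all the handles on both sides. The restrictions to $q_e=0$ for different edges commute, so the factor equals the one in genus zero.
\end{proof}

Let $\bk\in U_{\gen,n}$. Then $\sum_{j\in v}|k_j|<-2\chi(\Sigma_v)$ at every vertex. By \eqref{seiberg} we may therefore measure all edge factors of \eqref{chart} in $H_{-b}\otimes H_{-b}$, for a small $b$. If $t_0$ is large, the factors $e^{-t_ek_e^2/2}$ dominate the Gaussian growth of $\cB$ in $\mathbf p$. The kernels $T_q$ are non-negative and $G(0)$ is finite, and $\Mb_{\gen,n}$ is covered by finitely many charts. Hence \eqref{amplitude} converges absolutely. The function $A_{\gen,n}$ is continuous, symmetric and even on $U_{\gen,n}$. We extend $A_{0,3}=1$ to all momenta.

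\subsection{Removing the singularities}

By \eqref{odd}, an edge produces a singularity of the type $|k_e|$. We subtract it with a cutoff, and we need cutoffs that keep track of analyticity.

We call a sequence of smooth functions $f_N$ \emph{regular} if $|\partial^\alpha f_N|\leq C(CN)^{|\alpha|}$ for all $|\alpha|\leq N$. Sums and products of regular sequences are regular, and a bounded holomorphic function on a complex neighbourhood gives a constant regular sequence. Conversely, if a constant sequence is regular on a convex open set, then the function extends analytically to a neighbourhood of the closure. For each $\Lambda>0$ there is a regular sequence of even functions $\zeta_N$ that are supported in $[-\Lambda,\Lambda]$ and equal to $1$ on $[-\Lambda/2,\Lambda/2]$, see \cite[Theorem 1.4.2]{Hor}. Define
\begin{align}\label{W}
W_{\gen,n}^N(\bk)=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\int d\mathbf p\,\prod_e\hf|k_e|\,\zeta_N(k_e)\prod_vA_{\gen_v,n_v}\,.
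\end{align}
The sum is over the stable graphs of type $(\gen,n)$, and each $A_{\gen_v,n_v}$ is evaluated at the momenta entering $v$. The graph without edges contributes $A_{\gen,n}$. Graphs with a vertex of valence one have an edge with $k_e=0$ and are omitted. We write $\mathbf e_j$ for the standard basis of $\R^n$.

\begin{proposition}\label{regular}
Let $(\gen,n)\neq(0,3)$. Let $\bk^0$ be a point of $U_{\gen,n}$ or one of its boundary points $\mathbf e_i-\mathbf e_j$. If $\Lambda$ is small, then $W_{\gen,n}^N$ is regular on the intersection of $U_{\gen,n}$ with a ball around $\bk^0$.
\end{proposition}

\begin{proof}
By Lemma \ref{sewing}, the term $\Gamma$ of \eqref{W} is an integral over the corresponding stratum of $\Mb_{\gen,n}$. Take a smooth partition of unity subordinate to plumbing charts, use it on all strata, and absorb it in $\cB$. In one chart the strata are indexed by the subsets of the set of edges. Summing over them replaces the integration over each $q_e$ in \eqref{chart} by the operation
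\begin{align}\label{edge}
f\mapsto\int_{t>t_0}\big(f(q)-f(0)\big)e^{-tk^2/2}\,T_q\frac{dt\,d\theta}{2\pi}+f(0)\Big(G(|k|)+\hf|k|\zeta_N(k)\,\hP_k\otimes\hP_k\Big)\,,
\end{align}
where $k=k_e$ and $f$ is $\cB$ as a function of $q_e$.

Since $\cB$ is smooth, its iterated differences gain a factor $e^{-t_e}$ for every edge at which we take the first term. That term is therefore holomorphic in the strip $|\operatorname{Im}k|<1$. For $|k|\leq2\Lambda$, by \eqref{odd}, the bracket in the second term equals
\begin{align*}
\hf\big(G(k)+G(-k)\big)-\hf|k|\big(1-\zeta_N(k)\big)\,\hP_k\otimes\hP_k\,,
\end{align*}
which is regular. For $|k|\geq\Lambda$ the bracket is $G(|k|)$, which is holomorphic in a strip of fixed width. All these bounds hold with an extra factor $e^{-t_0k^2/4}$, which makes the integral over $\mathbf p$ converge. The factors $\cB$ and $\hP_{k_j}$ are holomorphic in the momenta. This proves the claim for $\bk^0\in U_{\gen,n}$.

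Now let $\bk^0=\mathbf e_1-\mathbf e_2$. The condition \eqref{seiberg} holds with a margin at every vertex, except at a sphere that carries $x_1$, $x_2$ and a single edge $e$. Put $\kappa_i=|k_i|$, $k=\kappa_1-\kappa_2$ and $a=\kappa_1+\kappa_2-2$. Both $k$ and $a$ are small, and $a<0$ on $U_{\gen,n}$. Let $\psi$ be the amplitude of this sphere paired with $\hP_{\kappa_1}\otimes\hP_{\kappa_2}$. By \eqref{seiberg} it is holomorphic near $\kappa_1=\kappa_2=1$, with values in $H_{-b}$. We claim that
\begin{align*}
\psi\equiv\frac{\one e^{-ac}f(\varphi)}{\ell(\kappa_1)\ell(\kappa_2)}\mod H_b\,,
\end{align*}
with $f\in L^2$ and the remainder both holomorphic. Indeed $\Psi_{\kappa_i}\equiv e^{-\kappa_ic}$ modulo $H_{-1/2}$ by \eqref{series}, and by \eqref{seiberg} this error contributes an element of $H_b$. The function $e^{-\kappa_ic}$ is the amplitude of a cap without potential, so \eqref{plane2} applies to the main term.

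With $\lambda=e^{\tau k^2/2}$ set
\begin{align*}
v=\frac{\one e^{-ac}\big(\lambda-e^{\tau(a^2/2-\sN)}\big)^{-1}f}{\ell(\kappa_1)\ell(\kappa_2)}\,,\qquad\psi'=\psi-(\lambda-T)v\,.
\end{align*}
The inverse has a simple pole along $k^2-a^2=-4(\kappa_1-1)(\kappa_2-1)=0$. It is cancelled by the zeros of $1/\ell(\kappa_i)$ at $\kappa_i=1$. Thus $v\in H_{-b}$ and, by \eqref{plane}, $\psi'\in H_b$ are holomorphic near $\kappa_1=\kappa_2=1$. On $U_{\gen,n}$ we have $\rho_{|k|}\psi=v+\rho_{|k|}\psi'$. By \eqref{Grho} and \eqref{odd}, $G(|k|)\psi$ is then a holomorphic function minus $\hf|k|(\hP_k,\psi')\hP_k$.

When $|k|<-a$ we have $(\hP_k,(\lambda-T)v)=0$, and hence $(\hP_k,\psi')=(\hP_k,\psi)$. Together with the factor of $\cB$ that belongs to the sphere, this pairing is $A_{0,3}=1$. By analyticity the identity for $(\hP_k,\psi')$ persists near $\kappa_1=\kappa_2=1$. So the term of \eqref{W} with the vertex $A_{0,3}=1$ cancels the singularity of this edge as before. The first term of \eqref{edge}, applied to $\psi$, is holomorphic by \eqref{Tbound}. The rest of the argument is unchanged.
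\end{proof}

\section{Conformal Ward identities}\label{sec:ward}

In the first two subsections we assume that $n\geq3$, $(\gen,n)\neq(0,3)$ and
\begin{align}\label{safe}
-\hf<k_j<0\,,\qquad\sum_jk_j=-1\,.
\end{align}
The missing unit of momentum is carried by a field at the point $z$. With $\bar J=2i\,\partial_{\bar z}X$ put
\begin{align*}
F=Z_0^{-25}\Big\langle V_{-1}(z)\prod_jV_{2-|k_j|}(x_j)\Big\rangle_g\,,\qquad Y=\E\Big[:\!(\bar J^2-\partial_{\bar z}\bar J)e^{iX}\!:(z)\prod_je^{ik_jX(x_j)}\Big]\,.
\end{align*}
The weights of $F$ at $z$ are $(-\frac54,-\frac54)$. The field in $Y$ is primary with weights $(\frac14,\frac94)$. To see this, let $a_m$ be the modes of $\bar J$. They satisfy $[a_m,a_{-m}]=2m$ and $[\bar L_m,a_{m'}]=-m'a_{m+m'}$. Hence $\bar L_1$ and $\bar L_2$ annihilate $(a_{-1}^2-a_{-2})v$ when $v$ is the Fock vacuum with $a_0=1$. In the plane, with the momentum $k$ inserted at the origin, the prefactor $\bar J^2-\partial_{\bar z}\bar J$ contributes
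\begin{align}\label{y}
k(k+1)\,\bar z^{-2}\,.
\end{align}

\subsection{BPZ equations}

We use the Ward identity of the free field with background charge $Q$, see \cite{KM,BGKR} and \cite[Appendix B]{Oik}. It states that $\cL+(1+6Q^2)\st$, applied to a free field correlation function divided by $Z_0^{1+6Q^2}$, replaces the field at $z$ by the constant term of its operator product with $Q\partial^2\phi-(\partial\phi)^2$. For $V_\alpha$ this term is $((Q+\alpha)\partial^2\phi-(\partial\phi)^2)V_\alpha$, whereas $\partial_z^2V_\alpha=(\alpha\partial^2\phi+\alpha^2(\partial\phi)^2)V_\alpha$. Therefore
\begin{align*}
\cD=\partial_z^2+\alpha^2\big(\cL+(1+6Q^2)\st\big)
\end{align*}
annihilates the correlation function if $1+\alpha(Q+\alpha)=0$. This is an identity for the state of a small disc around $z$. It remains true in the presence of a potential outside the disc, and of antiholomorphic derivatives at $z$. For $Q=0$ and $\alpha=i$ it gives
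\begin{align}\label{bpzM}
\cD_MY=0\,.
\end{align}
For $\gamma<2$ on the sphere, the next lemma is due to \cite{KRV1}, see also \cite{WX}.

\begin{lemma}\label{bpz}
We have $\cD_LF=0$ in the sense of distributions.
\end{lemma}

\begin{proof}
We prove $\cD F=0$ in local coordinates for $\gamma<2$ and $\alpha=-\gamma/2$, and then let $\gamma\to2$. Fix $z_0$ and let $|z-z_0|<\eps$. Define $F^\eps$ like $F$, but with the potential multiplied by a smooth function that vanishes on $B(z_0,2\eps)$, equals $1$ outside $B(z_0,3\eps)$, and has gradient $O(1/\eps)$.

Inserting $V_\gamma(y)$ near $z$, with or without the cutoff, gives a correlation function of size $O(|y-z|^{\gamma^2/2})$. This is seen by dropping the potential in a fixed neighbourhood of $z$. Its integral over $y\in B(z_0,3\eps)$ is $O(\eps^{2+\gamma^2/2})$, and thus $F^\eps-F=O(\eps^{2+\gamma^2/2})$.

All variations of the moduli can be performed inside the disc where the potential vanishes, so $F^\eps$ is differentiable in the moduli and smooth in $z$. If the cutoff were carried along by the Schiffer variation, the free field identity would give $\cD F^\eps=0$. Relative to the coordinate, the variation moves the cutoff by a vector field of size $O(1/\eps)$. Hence $\cD F^\eps=O(\eps^{-2}\eps^{2+\gamma^2/2})$.

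Now split a test function by a partition of unity of scale $\eps$ in $z$, and replace $F$ by $F^\eps$ on each piece. The derivatives of the partition cost a factor $\eps^{-2}$. So the pairing of $\cD F$ with the test function is $O(\eps^{\gamma^2/2})$ for every $\eps$, and it vanishes.
\end{proof}

\subsection{The integrated Ward identity}

For $I\subset\{1,\dots,n\}$ we write $\bk_I=(k_i)_{i\in I}$ and $k_I=\sum_{i\in I}k_i$.

\begin{proposition}\label{ward}
Under the assumptions \eqref{safe},
\begin{align}\label{wardeq}
\sum_j(k_j+1)A_{\gen,n}(\bk+\mathbf e_j)&=\frac12\int_0^1p(1-p)\,A_{\gen-1,n+2}(\bk,p,1-p)\,dp\\
&\quad+\frac12\sum k_Ik_J\,A_{\gen_1,|I|+1}(\bk_I,-k_I)\,A_{\gen_2,|J|+1}(\bk_J,-k_J)\,.\nonumber
\end{align}
The integral is absent if $\gen=0$. The last sum is over $\gen_1+\gen_2=\gen$ and ordered partitions $I\sqcup J=\{1,\dots,n\}$ into non-empty sets, such that both factors are stable.
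\end{proposition}

\begin{proof}
Let $h$ be a smooth function on $\M_{\gen,n}$ that equals $\sum_et_e$ plus a smooth function of $(m,q)$ in each plumbing chart. Let $\chi=\chi_0(h/L)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Near each $x_j$ choose a coordinate centered at $x_j$ and write $|z|=e^{-u}$. Let $\eta=\chi_0(u-u_0)$ there, and $\eta=1$ elsewhere.

The function $\chi\eta Y$ has compact support in $\M_{\gen,n+1}$. Lemmas \ref{adjoint} and \ref{bpz} give $\int F\,\cD_M(\chi\eta Y)\,\nu\,d^2z=0$. By \eqref{bpzM} this reads
\begin{align}\label{green}
\int\chi\,F\,[\cD_M,\eta]Y\;\nu\,d^2z=\int\eta\,FY\,\cL\chi\;\nu\,d^2z\,.
\end{align}
We multiply both sides by $C_\gen C_*^n/\prod_j\ell(|k_j|)$. We let $u_0\to\infty$ and then $L\to\infty$.

\smallskip
\emph{The left-hand side.} Fix $j$ and write $k=k_j=-\kappa$. Since $(\gen,n)\neq(0,3)$, \eqref{seiberg} allows us to pair the expansion in Lemma \ref{leg} with the rest of the surface. In the coordinate $z$ this gives, uniformly on the support of $\chi$,
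\begin{align*}
F=|z|^{2-\kappa}F_++\cR(\kappa)|z|^{2+\kappa}F_-+o(|z|^{2+\kappa})\,.
\end{align*}
Here $F_\pm$ is the $n$-point function $F_L$ with the weight $2-(1\pm\kappa)$ at $x_j$. By \eqref{schiffer}, the derivative terms of $\cD_M$ that act on $\eta$ are $z^{-2}(z\partial_z)^2$ to leading order. Together with \eqref{y} we get
\begin{align*}
[\cD_M,\eta]Y=k(k+1)\,|z|^{-4-\kappa}F_M\Big(\tfrac14\eta''(u)+\tfrac\kappa2\eta'(u)+O(|z|)\Big)\,,
\end{align*}
supported in $u_0+1\leq u\leq u_0+2$, where $F_M$ has the momenta $\bk+\mathbf e_j$. The $O(|z|)$ term contributes $O(e^{(2\kappa-1)u_0})$, which tends to $0$. The main term with $F_+$ vanishes, because $\int e^{2\kappa u}(\frac14\eta''+\frac\kappa2\eta')du=0$. The main term with $F_-$ has the factor $2\pi\int(\frac14\eta''+\frac\kappa2\eta')du=\pi k$. Moreover
\begin{align*}
\cR(\kappa)\frac{\ell(1+k)}{\ell(\kappa)}=\frac{\ell(1+k)}{\ell(k)}=-\frac1{k^2}\,.
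\end{align*}
So the point $x_j$ contributes $-\pi(k_j+1)\int\chi\,\omega_{\gen,n}(\bk+\mathbf e_j)$. The left-hand side of \eqref{green} thus tends to $-\pi$ times the left-hand side of \eqref{wardeq}.

\smallskip
\emph{The right-hand side.} We have $\cL\chi=L^{-1}\chi_0'(h/L)\,\cL h$. Since $\partial h$ is a smooth logarithmic one-form, $\cL h$ is a continuous family of quadratic differentials on the stable curves, with simple poles at the $x_j$ and double poles at the nodes. In the flat coordinates of the cylinders it is bounded, and it is $O(e^{-u})$ near $x_j$. At a node it equals $-\hf$, because $\cL\log q_e=1$ there.

We cover $\Mb_{\gen,n+1}$ by plumbing charts. There are three cases, according to the component of the stable curve that contains $z$. In each case we use the inequality
\begin{align*}
1+\sum_{j\in v}|k_j|<-2\chi(\Sigma_v)
\end{align*}
for the pieces of the curve with $z$ forgotten. It follows from \eqref{safe}, because a piece with $\chi(\Sigma_v)=-1$ carries at most two of the $x_j$.

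(i) The component stays stable when $z$ is forgotten. Then \eqref{seiberg} applies at all vertices, and $FY\cL h$ is integrable by the argument of Section \ref{sec:reg}. The contribution of the chart is $O(1/L)$.

(ii) The component is a sphere with $z$, $x_j$ and one node, whose cylinder has length $u$. The Liouville state is $O(e^{u(1+\kappa)^2/2})$ by Lemma \ref{leg}, the matter factor is $e^{-u(1-\kappa)^2/2}$, and $\cL h=O(e^{-u})$. The product $e^{(2\kappa-1)u}$ is integrable. Thus we may let $u_0\to\infty$, and the contribution is again $O(1/L)$.

(iii) The component is a sphere with $z$ and two nodes. Then $z$ lies on the cylinder of an edge $e$ and divides it into lengths $t_1$ and $t_2$. The rest of the surface receives momenta $p$ and $1-p$ through the two ends. The measure $FY\nu\,d^2z$ is given by \eqref{chart} with two changes. First, $\cB$ is multiplied by a polynomial, which by \eqref{y} equals $-p(1-p)$ at $t_1=t_2=\infty$. Second, up to rotations, the factor of $e$ becomes
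\begin{multline*}
e^{-t_1p^2/2-t_2(1-p)^2/2}\,T_{t_1}VT_{t_2}\,\frac{dt_1\,dt_2\,d\theta_1\,d\theta_2}{2\pi}\\
=\mathcal N_{t_1,t_2}\,\sqrt{\frac t{2\pi}}\,e^{-t(p-r)^2/2}\,dr\,dt\,\frac{d\theta_1\,d\theta_2}{2\pi}\,,
\end{multline*}
where $t=t_1+t_2$ and $r=t_2/t$.

By the bound in Lemma \ref{neck}, the mass per unit of $t$ is bounded. The part of it where some other edge is longer than $t'$ tends to zero as $t'\to\infty$, uniformly in $t$, because the integral $G(0)$ converges. We may therefore replace $h$ by $t$ in the limit $L\to\infty$. The Gaussian concentrates at $r=p$, so only $p\in[0,1]$ contributes. The values $p=0,1$ contribute nothing because of the factor $p(1-p)$. For $0<p<1$ the kernel $\mathcal N_{t_1,t_2}$ tends to $\hP_p\otimes\hP_{1-p}$. The angles give a factor $2\pi$, and $-\hf\int L^{-1}\chi_0'(t/L)\,dt=\hf$.

By Lemma \ref{sewing}, the limit is the integral over the boundary divisors of $\Mb_{\gen,n}$ of $-\pi p(1-p)$ times the integrand of the normalized curve. The momentum $p$ is integrated over $(0,1)$ for a non-separating node, and it equals $-k_I$ for a separating one. Ordering the two branches of the node gives a factor $\hf$. So the right-hand side of \eqref{green} tends to $-\pi$ times the right-hand side of \eqref{wardeq}.
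\end{proof}

\subsection{Zero momentum}

The region \eqref{safe} is empty for $n=2$. In that case we will use the following lemma.

\begin{lemma}\label{soft}
If $\bk\in U_{\gen,n}$ and all $k_j\neq0$, then
\begin{align}\label{softeq}
A_{\gen,n+1}(\bk,0)=\pi C_*\Big(2\gen-2+n-\hf\sum_j|k_j|\Big)A_{\gen,n}(\bk)\,.
\end{align}
\end{lemma}

\begin{proof}
For $\gamma<2$ and $\alpha_j=Q-|k_j|$, the KPZ identity \cite{KRV1,Oik} states that
\begin{align*}
\mu_\gamma\int_\Sigma\Big\langle V_\gamma(x)\prod_jV_{\alpha_j}(x_j)\Big\rangle_gdv_g(x)=\frac{\sum_j\alpha_j-Q\chi(\Sigma)}\gamma\Big\langle\prod_jV_{\alpha_j}(x_j)\Big\rangle_g\,.
\end{align*}
We let $\gamma\to2$ on a fixed surface. The proof of Lemma \ref{key}, applied to $e^{-M_\gamma}-e^{-M}$, shows that the operator $K$ built from $M_\gamma$ converges in norm. Hence the corresponding functions $\Psi_\kappa/\kappa$ converge in $H_{-b}$, uniformly for small $\kappa$. The field $V_\gamma$ has $\kappa=Q-\gamma$, and $\pi\mu_\gamma\kappa\to1$. So the cap amplitude of $\mu_\gamma V_\gamma$ tends to $\hP_0/\pi$.

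At distance $e^{-t}$ from $x_j$, the integrand is $e^{-tk_j^2/2}dt\,d\theta$ times a matrix element of $T_q$. The two amplitudes in this matrix element are bounded in $L^2$ by \eqref{seiberg}, so dominated convergence applies. Adding a point with zero momentum does not change $F_M$, and it multiplies $\nu$ by $d^2x$. Integration over $\M_{\gen,n}$ now gives \eqref{softeq}.
\end{proof}

\section{The matrix model amplitudes}\label{sec:mm}

\begin{proposition}\label{mmprop}
The functions $\Am_{\gen,n}$ are continuous, symmetric, even and piecewise polynomial, and $\Am_{0,3}=1$. They satisfy the conclusions of Propositions \ref{regular} and \ref{ward}. If exactly one $k_j$ is negative, they satisfy \eqref{softeq} with $\pi C_*$ replaced by $1$. Finally $\Am_{\gen,3}(1,-p,p-1)=0$ for $\gen\geq1$ and $0<p<1$.
\end{proposition}

\begin{proof}
We have $[J_{-k},J_k]=Rk$. With $\varsigma(x)=2\sinh(x/2)$, the boson--fermion correspondence (see e.g.\ \cite{OP}) gives, on states of charge zero,
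\begin{align*}
\sum_pe^{xp}:\!\psi_p^*\psi_p\!:\;=\frac1{\varsigma(x/R)}\sum_{m\geq2}\frac1{m!}\sum_{k_1+\dots+k_m=0}:\!\prod_{i=1}^m\frac{\varsigma(k_ix)}{Rk_i}J_{k_i}\!:\,.
\end{align*}
So at each order in $\hbar$, $\log S$ is a finite sum of vertices. A vertex of valence $m$ is $R^{1-m}$ times a polynomial in its momenta and in $1/R$. It occurs at the orders $\hbar^{m-2+2j}$ with $j\geq0$.

We expand $S$ by Wick's theorem. Each connected graph has order $R$, and the sums over its loop momenta become integrals. Thus $(-1)^{3\gen-3+n}\Am_{\gen,n}$ is a finite sum over connected graphs with ordered polynomial vertices and no self-loops. An edge, oriented by the order, has the propagator $\max(k_e,0)$. Each term is the integral of a polynomial over a polytope of flows. This gives continuity, symmetry and piecewise polynomiality, and the cubic vertex of order $\hbar$ gives $\Am_{0,3}=1$. Evenness holds because $S$ is diagonal and $J_{-k}$ is the transpose of $J_k$.

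The sign $(-1)^{3\gen-3+n}$ of a stable graph is the product of the signs of its vertices, times $-1$ for each edge. So by Wick's theorem again, the transform \eqref{W} changes the propagator into
\begin{align*}
\max(k,0)-\hf|k|\zeta_N(k)=\hf k+\hf|k|\big(1-\zeta_N(k)\big)\,,
\end{align*}
and adds self-loops with the propagator $-\hf|k|\zeta_N(k)$. The self-loops only change the polynomial vertices, by coefficients bounded in $N$. The new propagator is regular on bounded sets and vanishes for $k\leq-\Lambda$. The oriented graphs have no cycles, so the loop momenta stay bounded. This proves the conclusion of Proposition \ref{regular}.

Next let $L=\sum_p(p+\hf)\psi^*_{p+1}\psi_p$. Since $r(p+1)/r(p)=1+\hbar(p+\hf)$, the operator $SLS^{-1}$ has degree one in $\hbar$. As $S$ fixes the vacuum, $\langle\prod_jJ_{k_j}SL\rangle$ also has degree at most one. On the other hand $RL$ is a Virasoro generator, and
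\begin{align*}
L|0\rangle=\frac1{2R}\sum_{0<p<1}J_pJ_{1-p}|0\rangle\,.
\end{align*}
Insert this, decompose into connected expectations, divide by $R$ and let $R\to\infty$. The coefficient of $\hbar^{2\gen-2+n}$ vanishes, because $2\gen-2+n\geq2$. This is \eqref{wardeq}. Its left-hand side comes from the terms in which one factor is $\langle J_{k_j}J_{-k_j}\rangle=R|k_j|$.

Finally, let $k_1,\dots,k_m>0$ have sum $k$. Commuting the $J_{k_i}$ past the bilinear $S^{-1}J_{-k}S$ gives the formula of \cite{MPR},
\begin{align*}
\lim_{R\to\infty}\frac1R\Big\langle J_{-k}\,S\prod_iJ_{k_i}\Big\rangle=-\sum_{I\subset\{1,\dots,m\}}(-1)^{|I|}\int_0^{k_I}f(x)\,dx\,,\qquad f(x)=\frac{r(k-x)}{r(-x)}\,.
\end{align*}
To first order in $\eps$, adding a momentum $\eps$ replaces $f$ by $-\eps f'=\eps\hbar(k-\hbar\partial_\hbar)f$. This gives \eqref{softeq} with the constant $1$. For $k=1$ the function $f$ has degree one in $\hbar$, which gives the last claim.
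\end{proof}

\section{Proof of the main result}\label{sec:proof}

Convergence was shown in Section \ref{sec:reg}. We prove the equality by induction on $(\gen,n)$ in lexicographic order. It holds for $(0,3)$. Assume that it holds for all earlier pairs, and put
\begin{align*}
\delta=A_{\gen,n}-\Am_{\gen,n}\,,\qquad\delta'=A_{\gen,n+1}-\Am_{\gen,n+1}\,.
\end{align*}
For a function $f$ on the hyperplane $\sum k_j=0$ define
\begin{align*}
E_\pm f(\bk)=\sum_j(k_j\pm1)f(\bk\pm\mathbf e_j)\,,\qquad\sum_jk_j=\mp1\,.
\end{align*}
We use the same formula on the other parallel hyperplanes. For $\bk\in\R^{n+1}$ we write $k_{ij}=k_i+k_j$, and $\bk^{ij}$ denotes $\bk$ with $k_i$ and $k_j$ removed. Let
\begin{align*}
\mathcal K_n=\Big\{\sum_jk_j=0,\ \sum_j|k_j|\leq2\Big\}\,,\qquad\mathcal S_n=\Big\{\sum_jk_j=-1,\ \text{all }k_j\leq0\Big\}\,.
\end{align*}
Apart from its vertices $\mathbf e_i-\mathbf e_j$, the polytope $\mathcal K_n$ lies in $U_{\gen,n}$. If $\bk\in\mathcal S_n$, then $\bk+\mathbf e_j\in\mathcal K_n$.

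\medskip
\emph{Step 1: analyticity.} Subtract the expressions \eqref{W} of the two theories. For $(\gen,n)$, all graphs with an edge cancel by the induction hypothesis. By Propositions \ref{regular} and \ref{mmprop}, $\delta$ is analytic on $U_{\gen,n}$ and extends analytically to a neighbourhood of $\mathcal K_n$.

For $(\gen,n+1)$, the only graphs with an edge that do not cancel have one vertex of type $(\gen,n)$ and one of type $(0,3)$. Hence $\delta'+\hf\sum_{i<j}|k_{ij}|\zeta_N(k_{ij})\delta(k_{ij},\bk^{ij})$ is regular. Since $|k|(1-\zeta_N(k))$ is regular too, the function
\begin{align}\label{P}
P(\bk)=\delta'(\bk)+\frac12\sum_{i<j}|k_{ij}|\,\delta(k_{ij},\bk^{ij})
\end{align}
extends analytically to a neighbourhood of $\mathcal K_{n+1}$.

\medskip
\emph{Step 2: the Ward identities.} Subtracting \eqref{wardeq} for the two theories with $n+1$ points gives
\begin{align}\label{E1}
E_+\delta'(\bk)=-\sum_{i<j}k_{ij}(k_{ij}+1)\,\delta(k_{ij}+1,\bk^{ij})
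\end{align}
on an open subset of $\mathcal S_{n+1}$. For $\bk\in\mathcal S_{n+1}$, the sum of two entries of $\bk+\mathbf e_l$ is non-negative if one of them is the $l$-th, and non-positive otherwise. By \eqref{P} both sides of \eqref{E1} are therefore restrictions of analytic functions, and \eqref{E1} holds on all of $\mathcal S_{n+1}$. We claim that also
\begin{align}\label{E0}
E_+\delta=0\quad\text{near }\mathcal S_n\,.
\end{align}
For $n\geq3$ this follows from \eqref{wardeq} and analyticity.

If $n=2$, then $\gen\geq1$, so the theorem is already known in genus zero. Comparing \eqref{softeq} for $A_{0,4}=\Am_{0,4}$ gives $\pi C_*=1$. Write $\delta(p)$ for $\delta(p,-p)$, with $0<p<1$. Then $\delta'(p,-p,0)=(2\gen-p)\delta(p)$. Also $\delta'(1,-p,p-1)=0$. For the matrix model this is part of Proposition \ref{mmprop}, and the string amplitude vanishes there because $1/\ell(1)=0$. Now \eqref{E1} at $\bk=(0,-p,p-1)$ reads
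\begin{align*}
(1-p)(2\gen-1+p)\,\delta(1-p)+p(2\gen-p)\,\delta(p)=p(1-p)\big(\delta(1-p)+\delta(p)\big)\,.
\end{align*}
This says that $(2\gen-1)\big((1-p)\delta(1-p)+p\,\delta(p)\big)=0$, which is \eqref{E0}.

\medskip
\emph{Step 3: compatibility.} Fix $i<j$ and write $x=k_{ij}$. We apply $E_+$ to the term $|x|\delta(x,\bk^{ij})$ of \eqref{P} on $\mathcal S_{n+1}$. The shifts of $k_i$ and $k_j$ give $(x+2)(x+1)\delta(x+1,\bk^{ij})$. By \eqref{E0} the other shifts give $x(x+1)\delta(x+1,\bk^{ij})$. Combining this with \eqref{E1}, and then using evenness, we get
\begin{align}\label{EP}
E_\pm P(\bk)=\sum_{i<j}(k_{ij}\pm1)\,\delta(k_{ij}\pm1,\bk^{ij})\,.
\end{align}
By analyticity this holds in a neighbourhood of $\pm\mathcal S_{n+1}$, and in particular near the points $\mp\mathbf e_l$.

We may therefore compute $E_\mp E_\pm P$ near $\bk=0$ from \eqref{EP}. Using $E_\pm\delta=0$ as before, the pair $(i,j)$ contributes
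\begin{align*}
\big((x\mp2)x-(x\pm1)x\big)\,\delta(x,\bk^{ij})=\mp3x\,\delta(x,\bk^{ij})\,.
\end{align*}
On the other hand, the definition of $E_\pm$ gives $E_+E_-P-E_-E_+P=2(\sum_jk_j)P=0$. Hence
\begin{align}\label{cauchy}
\sum_{i<j}k_{ij}\,\delta(k_{ij},\bk^{ij})=0
\end{align}
for all small $\bk\in\R^{n+1}$ with sum zero. By Lemma \ref{hopf} below, $\delta$ is constant near $0$. It is then constant on the convex set $U_{\gen,n}$. For a constant, \eqref{E0} reads $(n-1)\delta=0$. Thus $\delta=0$, and the proof of Theorem \ref{main} is complete.\qed

\appendix

\section{Uniform moments of the chaos}\label{app:moments}

We prove \eqref{moments}. By Kahane's convexity inequality it suffices to consider the Dirichlet GFF in the unit disc, and by Fatou's lemma we may assume $\gamma<2$.

Let $0<s<1$. Parametrize a square by Moore's closed space-filling curve. This curve is $\hf$-H\"older and maps arc length to a multiple of the area. The pulled-back field $\gamma X$ has covariance at least $-\frac{\gamma^2}2\log|e^{i\theta}-e^{i\theta'}|-C$. By Kahane's inequality and the Fyodorov--Bouchaud formula for the circle \cite{Rem},
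\begin{align*}
\E\big[M_\gamma(B)^s\big]\leq C\mu_\gamma^s\,\frac{\Gamma(1-s\gamma^2/4)}{\Gamma(1-\gamma^2/4)^s}\,.
\end{align*}
The right-hand side is bounded in $\gamma$.

For negative moments we use the classical splitting argument. Let $B$ be the disc of radius $\hf$ and $f(\eps)=\sup_\gamma\mathbb P(M_\gamma(B)<\eps)$. The variable $M_\gamma(B)$ is positive and continuous in probability for $\gamma\in[\frac32,2]$, so $f(\eps)\to0$ as $\eps\to0$. Apply the Markov property in four disjoint discs inside $B$. It shows that $M_\gamma(B)$ is at least $e^{-\xi}$ times a sum of four independent copies of itself, where $\xi$ has Gaussian tails uniformly in $\gamma$. Thus $f(\eps^2)\leq f(\eps)^4+Ce^{-a\log^2\eps}$ for some $a>0$. Iteration gives $f(\eps)\leq Ce^{-a'\log^2\eps}$ with $a'>0$, so all negative moments are uniformly bounded.

\section{A functional equation}\label{app:hopf}

The following lemma is the known description of the local conservation laws of the Hopf equation, see \cite{LZ}. We include a short proof.

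\begin{lemma}\label{hopf}
Let $n\geq2$, and let $\delta$ be symmetric and analytic near the origin of the hyperplane $k_1+\dots+k_n=0$. If $\delta$ satisfies \eqref{cauchy}, then it is constant.
\end{lemma}

\begin{proof}
Each homogeneous part of the Taylor series satisfies \eqref{cauchy}. So we assume that $\delta$ is a homogeneous polynomial of degree $d>0$, and we show that it vanishes. For a Schwartz function $u$ on $\R$ let
\begin{align*}
I(u)=\int_{\sum k_j=0}\delta(\bk)\prod_j\hat u(k_j)\,.
\end{align*}
The variational derivative $\varrho$ of $I$ is a polynomial in $u,u_x,u_{xx},\dots$, with $d$ derivatives in each monomial. Equation \eqref{cauchy} says that $I$ is conserved by the flow $u_t=uu_x$. Linearizing, $\int\varrho\,v\,dx$ is conserved whenever $v_t=(uv)_x$. Hence $\varrho_t=u\varrho_x$. This is an identity between differential polynomials, so $\varrho$ is constant along the characteristics of any local solution.

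The characteristics are $x=\xi-tu_0(\xi)$. On them $u=u_0(\xi)$ and $\partial_x=(1-tu_0'(\xi))^{-1}\partial_\xi$. If $u_0'(\xi)<0$, then all $x$-derivatives of $u$ tend to zero along the characteristic as $t\to\infty$, and so does $\varrho$. Thus the polynomial $\varrho$ vanishes on the open set $\{u_x<0\}$. It follows that $\varrho=0$, hence $I=0$ and $\delta=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} E. Arbarello, M. Cornalba, P. Griffiths, \emph{Geometry of Algebraic Curves, Vol. II}, Springer, 2011.

\bibitem{APS} J. Aru, E. Powell, A. Sep\'ulveda, Critical Liouville measure as a limit of subcritical measures, \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{BRY} B. Balthazar, V. A. Rodriguez, X. Yin, The $c=1$ string theory S-matrix revisited, \emph{JHEP} 04 (2019), 145.

\bibitem{BGKR} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Semigroup of annuli in Liouville CFT, arXiv:2403.10914.

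\bibitem{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, Virasoro conformal blocks and modular functor from Liouville CFT, arXiv:2610.03540.

\bibitem{BS} A. Beilinson, V. Schechtman, Determinant bundles and Virasoro algebras, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{BK} A. Belavin, V. Knizhnik, Algebraic geometry and the geometry of quantum strings, \emph{Phys. Lett. B} 168 (1986).

\bibitem{CWYZ} S. Christian, Y. Wang, X. Yin, Y. Zhang, A sojourn through $c=1$ string theory, arXiv:2611.03792.

\bibitem{CER} S. Collier, L. Eberhardt, V. A. Rodriguez, $c=1$ strings as a matrix integral, arXiv:2604.06301.

\bibitem{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, Liouville quantum gravity on the Riemann sphere, \emph{Comm. Math. Phys.} 342 (2016).

\bibitem{DRV} F. David, R. Rhodes, V. Vargas, Liouville quantum gravity on complex tori, \emph{J. Math. Phys.} 57 (2016).

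\bibitem{Del} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{DK} P. Di Francesco, D. Kutasov, World-sheet and space-time physics in two-dimensional (super)string theory, \emph{Nucl. Phys. B} 375 (1992).

\bibitem{DMP} R. Dijkgraaf, G. Moore, R. Plesser, The partition function of 2D string theory, \emph{Nucl. Phys. B} 394 (1993).

\bibitem{Fay} J. Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, Segal's axioms and bootstrap for Liouville theory, arXiv:2112.14859.

\bibitem{GRV} C. Guillarmou, R. Rhodes, V. Vargas, Polyakov's formulation of $2d$ bosonic string theory, \emph{Publ. Math. IH\'ES} 130 (2019).

\bibitem{Ham} K. Hamada, Ward identities of $W_\infty$ symmetry and higher genus amplitudes in 2D string theory, arXiv:hep-th/9509025.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

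\bibitem{KM} N.-G. Kang, N. Makarov, Calculus of conformal fields on a compact Riemann surface, arXiv:1708.07361.

\bibitem{Kle} I. Klebanov, Ward identities in two-dimensional string theory, arXiv:hep-th/9201005.

\bibitem{KRV1} A. Kupiainen, R. Rhodes, V. Vargas, Local conformal structure of Liouville quantum gravity, \emph{Comm. Math. Phys.} 371 (2019).

\bibitem{KRV2} A. Kupiainen, R. Rhodes, V. Vargas, Integrability of Liouville theory: proof of the DOZZ formula, \emph{Ann. of Math.} 191 (2020).

\bibitem{LZ} S.-Q. Liu, Y. Zhang, On quasi-triviality and integrability of a class of scalar evolutionary PDEs, \emph{J. Geom. Phys.} 57 (2006).

\bibitem{MPR} G. Moore, R. Plesser, S. Ramgoolam, Exact S-matrix for two-dimensional string theory, \emph{Nucl. Phys. B} 377 (1992).

\bibitem{Oik} J. Oikarinen, Stress-energy in Liouville conformal field theory on compact Riemann surfaces, arXiv:2108.06767.

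\bibitem{OP} A. Okounkov, R. Pandharipande, Gromov--Witten theory, Hurwitz theory, and completed cycles, \emph{Ann. of Math.} 163 (2006).

\bibitem{Rem} G. Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory, \emph{Duke Math. J.} 169 (2020).

\bibitem{Ver} E. Verlinde, The master equation of 2D string theory, \emph{Nucl. Phys. B} 381 (1992).

\bibitem{WZ} E. Witten, B. Zwiebach, Algebraic structures and differential geometry in two-dimensional string theory, \emph{Nucl. Phys. B} 377 (1992).

\bibitem{WX} B. Wu, S. Xu, Ward identities: a geometric point of view and applications, arXiv:2608.11550.

\end{thebibliography}

\end{document}
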